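\documentclass[1p]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\RR{\mathbb{R}}
\def\C{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\TT{\mathbb{T}}
\def\HH{\mathcal{H}}
\def\KK{\mathcal{K}}
\def\FF{\mathcal{F}}
\def\OO{\mathcal{O}}
\def\XX{\mathcal{X}}
\def\LL{\mathcal{L}}
\def\GG{\mathcal{G}}
\def\NN{\mathcal{N}}
\def\AC{\mathcal{A}}
\def\bb{\mathfrak{b}}
\def\DD{\mathsf{D}}
\def\ii{\mathrm{i}}
\def\ee{\mathrm{e}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title{Non-oscillating Fatou flowers along characteristic directions in arbitrary dimension}
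\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the convergence along a definite direction of the orbits of a holomorphic germ of $(\C^n,0)$ tangent to the identity, of order $k+1$. We prove that every connected component of the set of characteristic directions contains a direction which is tangent either to a curve of fixed points or to $k$ disjoint parabolic curves. The characteristic directions may be degenerate and non-isolated. In particular, Abate's flower theorem, including the existence of a common tangent, holds in every dimension. The curves have iterated tangents of all orders, even if the germ has no formal invariant curve. They are obtained from approximate solutions of the invariance equation with components in a Hardy field. We show by an example that, for $n\ge 3$, components cannot be replaced by single directions.
\end{abstract}

\maketitle

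\tableofcontents

\section{Introduction}

We consider germs of holomorphic maps $F:(\C^n,0)\to(\C^n,0)$ of the form
\begin{equation}\label{defF}
F(z)=z+P(z)+O(|z|^{k+2}),
\end{equation}
where $P\neq0$ is a homogeneous polynomial map of degree $k+1\ge2$. If $n=1$, the Leau--Fatou theorem provides $k$ attracting petals. If $n\ge2$, the role of the petals is played by the parabolic curves, and a Fatou flower is a family of disjoint parabolic curves tangent to the same complex direction $[v]$. Such a direction has to be \emph{characteristic}, that is, $P(v)\in\C v$. See~\cite{Aba15} for a survey.

\'Ecalle~\cite{Eca85} and Hakim~\cite{Hak98} proved that a flower with $k$ petals exists along every characteristic direction which is non-degenerate, meaning that $P(v)\ne0$. It may happen that there is no such direction. For $n=2$, Abate~\cite{Aba01} proved that a flower exists whenever the fixed point is isolated. His theorem is the discrete counterpart of the separatrix theorem of Camacho and Sad~\cite{CS82}; see~\cite{BCL08}. Also for $n=2$, L\'opez-Hernanz and Rosas~\cite{LR20} proved that every characteristic direction is tangent to a curve of fixed points or to parabolic manifolds.

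These arguments break down for $n\ge3$. Vector fields need not have separatrices~\cite{GL92}, and maps need not have parabolic curves asymptotic to a formal invariant curve~\cite{AT03}. Moreover, blow-ups adapted to the map may fail to produce a non-degenerate direction~\cite{MR21}. The available results require a non-degenerate direction, a formal invariant curve~\cite{LRSV22}, or a particular form of the map~\cite{MR21,Mor26}. Whether the theorems of~\cite{Aba01} and~\cite{LR20} hold in higher dimension is recorded as an open question in~\cite[Remark~4.4]{Lop26}.

In this paper we answer this question. Abate's theorem holds for all $n$. The theorem of L\'opez-Hernanz and Rosas holds for all $n$ if it is stated for the connected components of the set of characteristic directions, while it fails for individual directions. In addition, our curves do not oscillate: they have a limit point after any finite sequence of blow-ups of points. This property of separatrices is therefore always available, although separatrices are not.

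We look for the curves as solutions of the \emph{invariance equation}
\begin{equation}\label{eq:inv}
F(\varphi(t))=\varphi(t+1).
\end{equation}
First we solve it approximately and then we correct the error. This is the scheme of~\cite{Hak98} and of the parametrization method~\cite{CFL03}; for parabolic points and non-polynomial approximations, see~\cite{BFM20}.

The difficulty lies in the first step, since we do not know the form of the solution, not even its leading term. Let $X$ be a polynomial vector field whose time one map is close to $F$. Given finitely many real polynomials $f$, a degree argument gives points near the origin at which the logarithmic derivatives $Xf/f$ are, up to a bounded error, proportional to $\log|f|$. In the limit over all finite families these points define an ordered valued differential field which obeys the rules of the asymptotic calculus of non-oscillating functions. The theorems of Aschenbrenner, van den Dries and van der Hoeven~\cite{ADH17,ADH24,vdH06}, on which we rely in an essential way, then yield a trajectory of $X$ with components in a Hardy field. The relation between non-oscillating trajectories and valuations was studied in~\cite{CMR05}, and transseries solutions of a single complex algebraic differential equation were constructed in~\cite{vdH01}. No reduction of singularities of vector fields is needed.

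For the second step we show that the linearized equation along such a trajectory can be solved with a loss of $4n+2$ powers of $t$. Since this loss does not depend on the trajectory, the degree of $X$ can be chosen in advance.

Section~\ref{sec:main} contains the statements. Section~\ref{sec:hardy} is concerned with the trajectories of $X$ and Section~\ref{sec:linear} with the linearized equations. They are combined in Section~\ref{sec:proof} to prove the main theorem. We close with some examples in Section~\ref{sec:examples}.

\section{Main result}\label{sec:main}

\subsection{Set up and hypothesis}

Let $F$ be of the form~\eqref{defF}. We denote by $|\cdot|$ the Euclidean norm, by $\langle\cdot,\cdot\rangle$ the Hermitian product and by $[z]\in\PP^{n-1}$ the class of $z\neq0$. The set
\[
\Char(P)=\{[v]\in\PP^{n-1}: P(v)\in\C v\}
\]
is algebraic, so it has finitely many connected components. It is not empty. Indeed, $[v:s]=[0:1]$ is a simple solution of the system $P(v)=s^kv$ in $\PP^n$ and, by B\'ezout's theorem, it cannot be the only one.

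We fix a connected component $Z$ of $\Char(P)$. Our only hypothesis is:
\begin{enumerate}
\item[HZ] No germ of analytic curve of fixed points of $F$ is tangent at the origin to a direction of $Z$.
\end{enumerate}

\begin{definition}\label{def:parabolic}
A parabolic curve is an injective holomorphic map $\psi:\Delta\to\C^n\setminus\{0\}$, where $\Delta\subset\C$ is a simply connected domain with $0\in\partial\Delta$, such that $\psi(s)\to0$ as $s\to0$, $F(\psi(\Delta))\subset\psi(\Delta)$ and $F^m\to0$ on $\psi(\Delta)$. It is tangent to $[v]$ if $[\psi(s)]\to[v]$ as $s\to0$.

It has iterated tangents if there are points $p_0=0,p_1,p_2,\dots$, each $p_m$ lying on the exceptional divisor of the blow-up of $p_{m-1}$, such that for all $m$ the lift of $\psi$ by the first $m$ blow-ups tends to $p_m$ as $s\to0$.
\end{definition}

We will work on the half-strips
\[
S(R,h)=\{t\in\C:\re t>R,\ |\im t|<h\},
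\]
and we always write $\tau=\re t$. Limits and estimates on a half-strip are understood as $\tau\to\infty$, uniformly in $\im t$. A function is \emph{flat} if it is $O(\tau^{-M})$ for every $M$.

\subsection{Flowers tangent to a characteristic direction}

\begin{theorem}\label{thm:main}
Let $F$ be of the form~\eqref{defF} and let $Z$ be a connected component of $\Char(P)$ satisfying HZ. Then there exist a unit vector $v$ with $[v]\in Z$, numbers $\alpha\in(0,1/k]$ and $R>0$, and injective holomorphic immersions
\[
\varphi_0,\dots,\varphi_{k-1}:S(R,1)\to\C^n\setminus\{0\}
\]
which solve~\eqref{eq:inv}, have pairwise disjoint images and satisfy:
\begin{enumerate}
\item[(1)] $|\varphi_j(t)|=\tau^{-\alpha+o(1)}$ and $\varphi_j(t)/|\varphi_j(t)|\to\ee^{-2\pi\ii j\alpha}v$. Hence the maps $s\mapsto\varphi_j(1/s)$ are parabolic curves tangent to $[v]$.
\item[(2)] These parabolic curves have iterated tangents.
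\item[(3)] If $f$ is a germ of holomorphic function at $0$, then either $f\circ\varphi_j$ is flat, or both $\log|f\circ\varphi_j|/\log\tau$ and $f\circ\varphi_j/|f\circ\varphi_j|$ have finite limits.
\end{enumerate}
\end{theorem}

Since $\Char(P)\ne\emptyset$, we obtain Abate's theorem in every dimension.

\begin{corollary}\label{cor:abate}
If the origin is an isolated fixed point of $F$, then $F$ has $k$ disjoint parabolic curves with iterated tangents, all of them tangent to the same characteristic direction.
\end{corollary}

\begin{remark}
Nothing is assumed on the dimension of $Z$. For instance, if $P(x,y,z)=(y^2,0,0)$, then $\Char(P)$ is the line $\{y=0\}$, so every characteristic direction is degenerate and none is isolated. When $Z$ has positive dimension, all but finitely many of its directions may fail to attract an orbit (Section~\ref{ex:component}). Our proof does not locate $[v]$ inside $Z$.
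\end{remark}

\begin{remark}
The existence of a tangent is not a consequence of~\eqref{eq:inv}, even at an isolated fixed point; see Section~\ref{ex:spiral}.
\end{remark}

\begin{remark}
Our curves are parametrized by half-strips, which is enough for Definition~\ref{def:parabolic}. We do not claim that they extend to sectors in the variable $t$, as in the non-degenerate case.
\end{remark}

\section{Non-oscillating solutions of polynomial vector fields}\label{sec:hardy}

Let $X=P+O(|z|^{k+2})$ be a holomorphic polynomial vector field on $\C^n$ and let $W\subset\PP^{n-1}$ be a compact semialgebraic set. We put
\begin{equation}\label{defGamma}
\Gamma=\{z\ne0:[z]\in W\},\qquad \Sigma_r=\{z\in\Gamma:|z|=r\}.
\end{equation}
In this section we assume:
\begin{enumerate}
\item[HX1] The interior of $W$ meets $\Char(P)$ and the boundary of $W$ does not.
\item[HX2] There are $c_0>0$ and an integer $L\ge1$ such that $|X(z)|\ge c_0|z|^L$ for all $z\in\Gamma$ close to $0$.
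\end{enumerate}

A \emph{Hardy field} is a field of germs at $+\infty$ of real functions which is closed under differentiation. Its elements have eventually constant sign and are eventually monotone. For the rest of the paper we fix a Hardy field $\HH$ which is maximal for inclusion, and we write $\KK=\HH[\ii]$.

\begin{theorem}\label{thm:hardy}
Assume HX1 and HX2. There exist a unit vector $v$ with $[v]\in W\cap\Char(P)$ and $\alpha\in(0,1/k]$ with the following property. For each $w=\ee^{-2\pi\ii j\alpha}v$, $0\le j<k$, the equation $\zeta'=X(\zeta)$ has a non-zero solution $\zeta\in\KK^n$ such that
\begin{equation}\label{asympzeta}
\zeta=O(t^{-1/L}),\qquad \frac{\zeta}{|\zeta|}\to w,\qquad \frac{t\zeta'}{|\zeta|}\to-\alpha w.
\end{equation}
\end{theorem}

The proof is given in Section~\ref{sec:proofhardy}, after recalling some results and proving two lemmas.

\subsection{Preliminary facts}\label{sec:prelim}

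Let $E$ be an ordered field with a derivation and a convex subring $\OO\ni1$. We write $f\preceq g$ if $f\in g\OO$, and $f\prec g$ if $g\preceq f$ fails. For vectors and complex elements these relations refer to the norms. One says that $E$ is a \emph{pre-$H$-field} if
\begin{enumerate}
\item[(P1)] $f>\OO$ implies $f'>0$;
\item[(P2)] $f\preceq1$ and $0\ne g\prec1$ imply $f'\prec g'/g$.
\end{enumerate}
In such a field l'H\^opital's rule holds: if $f,g\neq0$ are not units of $\OO$, then $f\prec g$ if and only if $f'\prec g'$. Hardy fields, in particular $\RR(t)$, are pre-$H$-fields, with $\OO$ the ring of bounded germs. For them $\preceq$ and $\prec$ are the usual $O$ and $o$.

An \emph{$H$-closed field} is, in the terminology of~\cite{ADH17}, a Liouville closed, $\omega$-free and newtonian $H$-field. We will only use that it is a real closed pre-$H$-field in which every element has a primitive, together with the next theorem.

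\begin{theorem}[Aschenbrenner, van den Dries, van der Hoeven]\label{thm:ADH}\
\begin{enumerate}
\item[(1)] Every pre-$H$-field extends to an $H$-closed field.
\item[(2)] Any two $H$-closed extensions of $\RR(t)$ satisfy the same first order sentences in $+,\cdot,{}',\le,\preceq$ with parameters in $\RR(t)$.
\item[(3)] The field $\TT$ of grid-based transseries in $t$ and the field $\HH$ are $H$-closed.
\item[(4)] Every monic linear differential operator with coefficients in $\KK$ maps $\KK$ onto $\KK$ and is a product of monic first order operators with coefficients in $\KK$.
\end{enumerate}
\end{theorem}

Item (1) is in~\cite[Sections~10.5 and~14.5]{ADH17}. Item (2) follows from the quantifier elimination of~\cite[Chapter~16]{ADH17}: the field $\RR(t)$ is grounded, so it has a unique expansion to the language used there~\cite[Section~16.3]{ADH17}. Item (3) is in~\cite{vdH06} and~\cite{ADH24}, and item (4) is among the corollaries in the introduction of~\cite{ADH24}.

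We also recall that $\HH$ is closed under integration and exponentiation~\cite{Ros83}, and that $\ee^{\ii\theta}\in\KK$ if $\theta\in\HH$ is bounded~\cite[Proposition~4.2]{ADH26}.

Finally we need the incomplete transbasis theorem~\cite[Section~4.4]{vdH06}. Applied to the transbasis $(\log t,t)$, it gives the following. For finitely many elements of $\TT[\ii]$ there are positive infinite $\bb_1,\dots,\bb_m\in\TT$, with $\log\bb_1\prec\dots\prec\log\bb_m$ and $\bb_p=t$ for some $p\ge2$, such that
\begin{equation}\label{transbasis}
\text{the given elements lie in }\TT_m,\qquad \log\bb_l\in\TT_{l-1}\quad(2\le l\le m).
\end{equation}
Here $\TT_l$ is the field of grid-based series with complex coefficients in the monomials $\bb_1^{\beta_1}\cdots\bb_l^{\beta_l}$, $\beta\in\RR^l$. A series is grid-based if, up to a monomial factor, its support lies in a monoid generated by finitely many monomials $\prec1$. These series are differentiated term by term.

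\subsection{A degree argument}

The first lemma is an invariant direction statement of Birkhoff--Kellogg type, localized in $\Gamma$.

\begin{lemma}\label{lem:degree}
There are $\delta\in(0,1/2)$ and $r_0>0$ such that, if $0<r\le r_0$ and $\eta:\Sigma_r\to\C^n$ is continuous with $|\eta(z)-z|\le\delta r$, then $X(z)=-c\,\eta(z)$ for some $z\in\Sigma_r$ and $c>0$.
\end{lemma}

\begin{proof}
By HX1, compactness and homogeneity, there are $a>0$ and $\delta\in(0,1/2)$ such that
\begin{equation}\label{lateral}
|P(z)+cy|\ge3a|z|^{k+1}\qquad\text{if }[z]\in\partial W,\ |y-z|\le\delta|z|,\ c\in\RR.
\end{equation}
We take $r_0$ so small that $X(z)\ne0$ and $|X(z)-P(z)|\le a|z|^{k+1}$ for $z\in\Gamma$, $|z|\le r_0$. Let $r\le r_0$ and $\mu=\min_{\Sigma_r}|X|>0$. We extend $\eta$ to $\Gamma$ by $\eta(sz)=s\eta(z)$, $s>0$.

First we perturb $X$ to create a zero. Let $[e]$ be in the interior of $W$ with $P(e)=\lambda e$, let $\ell$ be a linear form with $\ell(e)=1$ and put
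\[
Q(z)=s_1\ell(z)^kz+s_2\ell(z)^k\big(z-\ell(z)e\big),\qquad G(z)=P(z)+Q(z)+z .
\]
If $\lambda+s_1\neq0$ and $\kappa^k(\lambda+s_1)=-1$, then $G(\kappa e)=0$ and, by Euler's identity, $DG(\kappa e)e=-ke$. The map induced by $DG(\kappa e)$ on $\C^n/\C e$ is $s_2\kappa^k\Id$ plus a map independent of $s_2$. Hence there are arbitrarily small $s_1,s_2$ for which $DG(\kappa e)$ is invertible. We fix them so that, moreover, $|Q(z)|\le a|z|^{k+1}$ everywhere and $|Q|\le\mu/3$ on $\Sigma_r$.

As $\varepsilon\to0^+$, the maps $z\mapsto\varepsilon^{-1-1/k}(X+Q+\varepsilon\Id)(\varepsilon^{1/k}z)$ converge to $G$ on compact sets. So we can fix $0<\varepsilon\le\mu/(3r)$ such that $X+Q+\varepsilon\Id$ has a zero $z_*$ in the interior of $\Gamma$ with $|z_*|<r$. Then we choose $0<r'<|z_*|$ such that $|X|+|Q|<\varepsilon r'/2$ on $\Sigma_{r'}$, and we set
\[
\Omega=\{z\in\operatorname{int}\Gamma: r'<|z|<r\}.
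\]

Consider the homotopy
\[
X(z)+(1-s)Q(z)+\varepsilon\big((1-s)z+s\eta(z)\big),\qquad s\in[0,1].
\]
It does not vanish on $\partial\Omega$: on $\Sigma_r$ the term $X$ dominates, on $\Sigma_{r'}$ the last term dominates, and over $\partial W$ we have~\eqref{lateral}. For $s=0$ the map is holomorphic and vanishes at $z_*$, so its degree on $\Omega$ is positive. Therefore $X+\varepsilon\eta$ has positive degree on $\Omega$.

For large $c$ the map $X+c\eta$ has no zero in $\overline\Omega$. It follows that for some $c>\varepsilon$ it vanishes at a point of $\partial\Omega$. As before, this point is neither in $\Sigma_{r'}$ nor over $\partial W$, so it belongs to $\Sigma_r$.
\end{proof}

\subsection{Logarithmic derivatives}

We identify $\C^n$ with $\RR^{2n}$, with coordinates $x_1,\dots,x_{2n}$. For $f\in\RR[x]$ we write $Xf(z)=Df(z)X(z)$, which is again a real polynomial. We agree that $0\log0=0$.

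\begin{lemma}\label{lem:log}
Let $\FF\subset\RR[x]\setminus\{0\}$ be a finite set containing the coordinates. There is $C\ge1$ such that, for every small enough $r$, there exist $z\in\Sigma_r$ and $c>0$ with
\begin{equation}\label{logineq}
\big|Xf(z)-c\,f(z)\log|f(z)|\big|\le c\,C\,|f(z)|,\qquad f\in\FF.
\end{equation}
\end{lemma}

\begin{proof}
We first claim that, for a suitable $C$, the convex set
\[
V(z)=\big\{\xi\in\RR^{2n}:\big|Df(z)\xi-f(z)\log|f(z)|\big|\le C|f(z)|\text{ for all }f\in\FF\big\}
\]
is non-empty whenever $|z|\le1$. We apply Hironaka's theorem, in the form~\cite[Corollary~4.9]{BM88}, to the product of the elements of $\FF$. It gives a proper surjective real analytic map $\pi$ from a manifold onto $\RR^{2n}$ such that, in suitable coordinates $y$ around any point, every $f\circ\pi$ has the form $g=u\prod y_l^{a_l}$ with $u$ nowhere zero. In such a chart the continuous vector field $\Xi=\sum y_l\log|y_l|\,\partial_{y_l}$ satisfies
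\[
\Xi g=g\log|g|+g\,\big(\Xi u/u-\log|u|\big).
\]
The last factor is locally bounded, and the preimage of the closed unit ball is compact. So, for some $C\geq1$, the vectors $D\pi(y)\Xi(y)$ with $\pi(y)=z$, computed in finitely many relatively compact charts, prove the claim.

Let $z\in\Sigma_r$ and $\xi\in V(z)$. Since the coordinates belong to $\FF$ and $|x_l|\log(r/|x_l|)\le r$, we have
\[
\Big|\frac{\xi}{\log r}-z\Big|\le\frac{\sqrt{2n}\,(C+1)}{|\log r|}\,r\le\frac{\delta r}2
\]
for small $r$. Given $0<\varepsilon<\delta r/2$, we take a finite partition of unity $\{\chi_j\}$ on $\Sigma_r$, with $\chi_j$ supported within distance $\varepsilon$ of a point $z_j\in\Sigma_r$, and vectors $\xi_j\in V(z_j)$. Put $\xi_\varepsilon=\sum\chi_j\xi_j$. Lemma~\ref{lem:degree} applies to $\eta=\xi_\varepsilon/\log r$. As $\log r<0$, it gives $z_\varepsilon\in\Sigma_r$ and $c_\varepsilon>0$ with $X(z_\varepsilon)=c_\varepsilon\xi_\varepsilon(z_\varepsilon)$.

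On $\Sigma_r$ both $|X|$ and $|\xi_\varepsilon|$ lie between positive constants independent of $\varepsilon$. So, along a sequence $\varepsilon\to0$, we have $z_\varepsilon\to z$ and $c_\varepsilon\to c>0$. The inequalities which define $V(z)$ are continuous in $(z,\xi)$ and convex in $\xi$. Hence $X(z)/c\in V(z)$, which is~\eqref{logineq}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hardy}}\label{sec:proofhardy}

We first obtain one solution in transseries. Then we get the others by letting $t$ turn formally around infinity, and finally we transfer all of them to $\HH$.

\begin{lemma}\label{lem:trans}
There exists $\zeta\in\TT[\ii]^n$ such that
\begin{equation}\label{system}
\zeta'=X(\zeta),\qquad \zeta\prec1,\qquad\zeta\in\Gamma,\qquad|X(\zeta)|\ge c_0|\zeta|^L ,
\end{equation}
where $\zeta\in\Gamma$ means that $\zeta$ satisfies the polynomial conditions defining $\Gamma$.
\end{lemma}

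\begin{proof}
Let $I$ be the family of all sets $\FF$ as in Lemma~\ref{lem:log} and let $\exp_m$ be the $m$-th iterate of the exponential. For each $\FF\in I$ we take $C_\FF$, $z_\FF$ and $c_\FF$ from that lemma, with $r$ so small that HX2 applies and
\begin{equation}\label{small}
|z_\FF|\le1/\exp_{\#\FF}(C_\FF).
\end{equation}
We fix an ultrafilter on $I$ containing all the sets $\{\FF:f\in\FF\}$, $f\ne0$. Let $\RR^*$ be the corresponding ultrapower of $\RR$, and let $C$, $\zeta$, $c$ be the classes of $(C_\FF)$, $(z_\FF)$, $(c_\FF)$. Then~\eqref{logineq} holds in $\RR^*$ at $z=\zeta$ for \emph{every} $f\in\RR[x]$.

In particular $f(\zeta)=0$ implies $Xf(\zeta)=0$. Hence $f(\zeta)\mapsto Xf(\zeta)$ defines a derivation of the ordered field $E\subset\RR^*$ generated over $\RR$ by the real coordinates of $\zeta$, and $\zeta'=X(\zeta)$. Applying~\eqref{logineq} to a numerator and a denominator we get
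\begin{equation}\label{logder}
\Big|\frac{g'}{c\,g}-\log|g|\Big|\le2C,\qquad g\in E\setminus\{0\}.
\end{equation}

The set
\[
\OO^*=\{a\in\RR^*:|a|\le\exp_m(C)\text{ for some }m\}
\]
is a convex subring of $\RR^*$, and $a>\OO^*$ implies $\log a>\OO^*$. We check that $E$, with $\OO=\OO^*\cap E$, is a pre-$H$-field. If $f>\OO$, then $\log f>2C$ and~\eqref{logder} gives $f'>0$. This is (P1). If $f\preceq1$, then $|f'|/c\le1+f^2+2C|f|$, so $f'/c\in\OO^*$. If $0\ne g\prec1$, then $\log|g|\notin\OO^*$, so $g'/(cg)\notin\OO^*$. These two facts give (P2).

By~\eqref{small}, $\zeta\prec1$. Thus~\eqref{system} is solved in an $H$-closed extension $\widehat E$ of $E$, which exists by Theorem~\ref{thm:ADH}(1). Let $t\in\widehat E$ satisfy $t'=1$. The element $g=|\zeta|^2$ satisfies $0\neq g\prec1$ and $g'/g\preceq|\zeta|\prec1$. By (P2), $t\preceq1$ is impossible, and then $t>0$ by (P1). So $\widehat E$ extends the pre-$H$-field $\RR(t)$. The solvability of~\eqref{system} is a first order sentence with real parameters. By Theorem~\ref{thm:ADH}(2) and~(3), it holds in $\TT$.
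\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:hardy}]
Let $\zeta$ be given by Lemma~\ref{lem:trans} and $\rho=|\zeta|$. There is a unit vector $v\in\C^n$ with $\zeta-\rho v\prec\rho$, and $[v]\in W$ because $W$ is closed. By l'H\^opital's rule, $\zeta'-\rho'v\prec\rho'$. On the other hand, $X(\zeta)-\rho^{k+1}P(v)\prec\rho^{k+1}$. Thus $P(v)$ is zero or proportional to $v$, that is, $[v]\in\Char(P)$. Moreover
\[
\rho^L\preceq\rho'\preceq\rho^{k+1}.
\]
By (P2), $\rho'\prec1/t$, and the upper bound above says that $(\rho^{-k})'\preceq t'$. Therefore
\begin{equation}\label{boundsrho}
t^{-1/k}\preceq\rho\preceq t^{-1/L}.
\end{equation}

We expand the components of $\zeta$ as in~\eqref{transbasis}. By~\eqref{boundsrho}, the dominant monomial of $\zeta$ does not involve $\bb_{p+1},\dots,\bb_m$, and its exponent in $\bb_p=t$ is $-\alpha$ with $1/L\le\alpha\le1/k$.

Let $\DD=t\,d/dt$ and $\gamma_l=\DD\bb_l/\bb_l$, so that our equation reads $\DD\zeta=tX(\zeta)$. By~\eqref{transbasis} and induction, $d/d\bb_1$ preserves every $\TT_l$. Since $\DD=(d\log t/d\bb_1)^{-1}d/d\bb_1$ and $\log t\in\TT_{p-1}$, we obtain
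\[
\gamma_l\in\TT_{p-1}\quad(l<p),\qquad\gamma_p=1,\qquad\gamma_l\in\TT_{l-1}\quad(l>p).
\]
Also $\gamma_l\prec1$ for $l<p$, because $\log\bb_l\prec\log t$.

Suppose that $m>p$. The components of $\zeta$ contain no positive power of $\bb_m$. On such series, taking the coefficient of $\bb_m^0$ is a ring homomorphism which fixes $t$ and commutes with $\DD$. It sends $\zeta$ to a solution in $\TT_{m-1}^n$ with the same dominant term. Repeating this, we may assume that $m=p$.

Now $\DD=\DD_0+\DD_1$, where the derivations $\DD_0$ and $\DD_1$ multiply the monomial $\bb_1^{\beta_1}\cdots\bb_p^{\beta_p}$ by $\beta_p$ and by $\sum_{l<p}\beta_l\gamma_l$, respectively. Let $\sigma_0$ be the automorphism of $\TT_p$ which multiplies this monomial by $\ee^{2\pi\ii\beta_p}$. The three operators commute, since $\gamma_1,\dots,\gamma_{p-1}$ lie in $\TT_{p-1}$. Since these series are grid-based and $\prec1$, the formula
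\[
\sigma=\sigma_0\circ\sum_{q\ge0}\frac{(2\pi\ii\,\DD_1)^q}{q!}
\]
defines a $\C$-algebra automorphism of $\TT_p$. It fixes $t$, commutes with $\DD$ and acts on dominant terms as $\sigma_0$ does. Hence $\tilde\zeta=\sigma^j\zeta$ is a non-zero solution of $\tilde\zeta'=X(\tilde\zeta)$ and, with $w=\ee^{-2\pi\ii j\alpha}v$,
\[
|\tilde\zeta|^L\preceq1/t,\qquad\tilde\zeta-|\tilde\zeta|w\prec\tilde\zeta,\qquad t\tilde\zeta'+\alpha\tilde\zeta\prec\tilde\zeta .
\]
The existence of such a solution is a first order sentence with parameters in $\RR(t)$. By Theorem~\ref{thm:ADH} it holds in $\HH$, where it amounts to~\eqref{asympzeta}.
\end{proof}

\section{The linearized equations}\label{sec:linear}

We say that a holomorphic function on a half-strip is \emph{of Hardy type} if its restriction to the real axis has components in $\KK$. Let $A$ be a bounded $n\times n$ matrix function of Hardy type on some $S(R_0,2)$. If $Y$ is a fundamental matrix of $u'=Au$, we define
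\begin{equation}\label{defL}
\Psi(t)=Y(t+1)Y(t)^{-1},\qquad \LL u(t)=u(t+1)-\Psi(t)u(t).
\end{equation}
They do not depend on the choice of $Y$. For $R\ge\max\{R_0,1\}$ and an integer $M$, let $\XX_M(R)$ be the Banach space of holomorphic maps $u:S(R,2)\to\C^n$ with
\[
\|u\|_M=\sup\tau^M|u(t)|<\infty .
\]
Throughout the rest of the paper,
\[
\nu=4n+2 .
\]

\begin{theorem}\label{thm:linear}
The following statements hold.
\begin{enumerate}
\item[(1)] If $g\in\XX_M(R)$ is of Hardy type, then $u'=Au+g$ has a solution $u\in\XX_{M-\nu}(R')$ of Hardy type, for some $R'\geq R$.
\item[(2)] For each $M$ and all large $R$ there is a linear operator $\GG:\XX_M(R)\to\XX_{M-\nu}(R)$ with $\LL\GG=\Id$, whose norm is bounded independently of $R$.
\item[(3)] There is $M_*$ such that every $u\in\XX_{M_*}(R)$ with $\LL u=0$ is flat.
\end{enumerate}
\end{theorem}

\begin{remark}
The number $M_*$ and the norm of $\GG$ depend on $A$, but $\nu$ does not. This is what will allow us to truncate the vector field before knowing the trajectory.
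\end{remark}

\subsection{Reduction to diagonal form}

\begin{lemma}\label{lem:scalar}
Let $a,g\in\KK$ with $g=O(t^m)$, where $m$ is an integer. Then $y'=ay+g$ has a solution $y\in\KK$ with $y=O(t^{m+2})$.
\end{lemma}

\begin{proof}
We write $E=\exp\int a=|E|\ee^{\ii\theta}$, with $|E|,\theta\in\HH$. The germ $\mu=t^{m+2}/|E|$ is eventually monotone, and $g/E=O(t^{-2}\mu)$. We put $y_1=E\int_{t_0}^tg/E$, with $t_0$ large if $\mu$ is non-decreasing and $t_0=\infty$ otherwise. In both cases $y_1$ is a solution and $y_1=O(t^{m+2})$.

By Theorem~\ref{thm:ADH}(4) there is a solution $y_0\in\KK$, and $y_1=y_0+cE$ with $c\in\C$. If $c=0$ or $\theta$ is bounded, then $y_1\in\KK$ and we are done. If $y_0=0$, we take $y=0$. In the remaining case $|\theta|\to\infty$, while $y_0/|y_0|$ converges. So $cE/y_0$ is real and positive at arbitrarily large values of $t$, and there $|y_0|\le|y_1|$. Since $|y_0|t^{-m-2}$ is eventually monotone, it is bounded, and we take $y=y_0$.
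\end{proof}

The next proof starts with Perron's unitary triangularization, carried out over $\KK$.

\begin{lemma}\label{lem:diag}
There are an invertible matrix $T$ over $\KK$, with $T,T^{-1}=O(t^{2n})$, and a bounded diagonal matrix $\Lambda=\diag(\lambda_1,\dots,\lambda_n)$ over $\KK$ such that $T'=AT-T\Lambda$.
\end{lemma}

\begin{proof}
Let $\nabla=d/dt-A$ act on $\KK^n$. By the cyclic vector lemma there is $f_n$ such that $f_n,\nabla f_n,\dots,\nabla^{n-1}f_n$ is a basis. By Theorem~\ref{thm:ADH}(4), $(\nabla-a_1)\cdots(\nabla-a_n)f_n=0$ for some $a_j\in\KK$. Setting $f_{j-1}=(\nabla-a_j)f_j$ we get a basis $f_1,\dots,f_n$ such that $\nabla$ preserves the span of $f_1,\dots,f_j$ for each $j$.

Since $\HH$ is real closed, the Gram--Schmidt process turns this basis into the columns of a unitary matrix $U$ over $\KK$. Then $B=U^{-1}(AU-U')$ is upper triangular. It is bounded, because the derivative of a bounded element of $\KK$ tends to zero. Let $\Lambda$ be its diagonal part.

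We look for an upper triangular $V$, with ones on the diagonal, such that $V'=BV-V\Lambda$. This means that
\[
V_{lj}'=(\lambda_l-\lambda_j)V_{lj}+\sum_{l<q\le j}B_{lq}V_{qj},\qquad l<j .
\]
By Lemma~\ref{lem:scalar} and induction on $j-l$, there are solutions $V_{lj}=O(t^{2(j-l)})$ in $\KK$. The entries of $V^{-1}=\sum_{q<n}(\Id-V)^q$ obey the same bounds. We take $T=UV$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:linear}}

The difference equation will be reduced to the following scalar one.

\begin{lemma}\label{lem:diff}
Let $R\ge1$ and let $\mu>0$ be monotone on $[R,\infty)$ with $|\mu'/\mu|\le C_1$. For $G$ holomorphic on $S(R,2)$ with $|G(t)|\le N\tau^{-2}\mu(\tau)$, the equation
\[
x(t+1)-x(t)=G(t)
\]
has a holomorphic solution on $S(R,2)$, linear in $G$, with $|x(t)|\le C_2N\mu(\tau)$. The constant $C_2$ depends only on $C_1$.
\end{lemma}

\begin{proof}
If $\mu$ is non-increasing we take $x(t)=-\sum_{l\ge0}G(t+l)$.

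Otherwise we fix a smooth $\chi_0:\RR\to[0,1]$ which equals $0$ on $(-\infty,1/3]$ and $1$ on $[2/3,\infty)$. We put $\chi(t)=\chi_0(\tau-R)$, extend $\chi G$ by zero to $\tau\le R$ and define
\[
x_0(t)=\sum_{l\ge1}(\chi G)(t-l)-(1-\chi(t))G(t).
\]
This is a smooth solution and $|x_0(t)|\le2N\mu(\tau)$. Since $G$ is holomorphic, $\bar\partial x_0$ is $1$-periodic. It equals $G\,\bar\partial\chi$ for $R<\tau\le R+1$, so it is bounded by a constant times $N\mu(R)$.

The map $t\mapsto\ee^{2\pi\ii t}$ identifies periodic functions on $S(R,2)$ with functions on a fixed annulus. The Cauchy transform on this annulus gives a periodic function $x_1$ with $\bar\partial x_1=\bar\partial x_0$, also bounded by a constant times $N\mu(R)$. As $\mu(R)\le\mu(\tau)$, the function $x=x_0-x_1$ has the required properties.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:linear}]
(1) On the real axis the change $u=Ty$ gives $y'=\Lambda y+T^{-1}g$. By Lemmas~\ref{lem:scalar} and~\ref{lem:diag} we get a solution $u\in\KK^n$ with $u=O(t^{\nu-M})$. It extends holomorphically to a half-strip because the equation is linear. Since $A$ is bounded, Gronwall's lemma on vertical segments shows that the bound persists.

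(2) We choose $Y$ so that $Y=T\exp\int\Lambda$ on the real axis, and put $e_j=|\exp\int\lambda_j|\in\HH$. Note that $e_j'/e_j$ is bounded. Let $y_j$ be the columns of $Y$ and $y_j^*$ the rows of $Y^{-1}$. Again by Gronwall's lemma, on the half-strip we have
\begin{equation}\label{boundsY}
y_j(t)=O\big(\tau^{2n}e_j(\tau)\big),\qquad y_j^*(t)=O\big(\tau^{2n}/e_j(\tau)\big).
\end{equation}
For $u=\sum x_jy_j$, the equation $\LL u=g$ becomes
\[
x_j(t+1)-x_j(t)=y_j^*(t+1)g(t),\qquad j=1,\dots,n.
\]
The right-hand side is bounded by a constant times $\|g\|_M\tau^{-2}\mu_j(\tau)$, where $\mu_j=t^{2n+2-M}/e_j\in\HH$. For large $R$ we can apply Lemma~\ref{lem:diff} with $\mu=\mu_j$. By~\eqref{boundsY}, $|x_jy_j|\le C\|g\|_M\tau^{\nu-M}$ with $C$ independent of $R$.

(3) If $e_j$ is not flat, then $e_j\ge t^{-a}$ eventually, for some $a$. We take $M_*>2n+a$ for all such $j$. Let $u\in\XX_{M_*}(R)$ with $\LL u=0$. The functions $x_j=y_j^*u$ are $1$-periodic and, by~\eqref{boundsY}, bounded. If $e_j$ is not flat, then $x_j\to0$, so $x_j=0$. The remaining terms $x_jy_j$ are flat.
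\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{The first approximation}

Let $W$ be a compact semialgebraic neighborhood of $Z$ with $W\cap\Char(P)=Z$. It satisfies HX1. Let $\Gamma$ be as in~\eqref{defGamma}.

The map $F$ has no fixed points in $\Gamma$ close to $0$. Otherwise their directions would accumulate at some $[e]\in W$ with $P(e)=0$, so that $[e]\in Z$. The strict transform of the set of fixed points by the blow-up of $0$ would pass through $[e]$. It would then contain a germ of curve through $[e]$ not contained in the exceptional divisor, contradicting HZ. By the \L ojasiewicz inequality~\cite[Section~6]{BM88}, there are $c>0$ and an integer $L\ge k+1$ such that
\begin{equation}\label{loja}
|F(z)-z|\ge c|z|^L\qquad\text{for $z\in\Gamma$ close to $0$}.
\end{equation}

The germ $F$ is the formal time one map of a formal vector field of the form $P+O(|z|^{k+2})$. We denote by $X_N$ its truncation at degree $N$ and by $\Phi^N_s$ the flow of $X_N$. Then
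\begin{equation}\label{trunc}
F(z)-\Phi^N_1(z)=O(|z|^{N+1}).
\end{equation}
We set
\[
M_1=2\nu+2,\qquad X=X_{LM_1},\qquad\Phi_s=\Phi_s^{LM_1}.
\]
Near the origin $|\Phi_1(z)-z|\le2|X(z)|$. Hence~\eqref{loja} and~\eqref{trunc} show that $X$ satisfies HX2 with the same $L$.

Let $v$ and $\alpha$ be given by Theorem~\ref{thm:hardy}; note that $[v]\in Z$. We fix $j$, put $w=\ee^{-2\pi\ii j\alpha}v$ and take the corresponding solution $\zeta$. It extends to a holomorphic solution on some $S(R_0,2)$ by
\begin{equation}\label{extension}
\zeta(\tau+\ii y)=\Phi_{\ii y}(\zeta(\tau)),
\end{equation}
and there $\zeta=O(\tau^{-1/L})$. The matrix $A=DX(\zeta)$ is bounded and of Hardy type, so Section~\ref{sec:linear} applies. The matrix in~\eqref{defL} is $\Psi(t)=D\Phi_1(\zeta(t))$.

By~\eqref{trunc}, $DF(\zeta)-\Psi=O(\tau^{-M_1})$. Likewise, $DX_{LM}(\zeta)-A=O(\tau^{-M_1})$ for each $M\ge M_1$. Consequently, if $z_1$ and $z_2$ are at distance $O(\tau^{-\nu-1})$ from $\zeta(t)$, then
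\begin{align}
|F(z_1)-F(z_2)-\Psi(t)(z_1-z_2)|&\le C\tau^{-\nu-1}|z_1-z_2|,\label{lipF}\\
|X_{LM}(z_1)-X_{LM}(z_2)-A(t)(z_1-z_2)|&\le C_M\tau^{-\nu-1}|z_1-z_2|.\label{lipX}
\end{align}

\subsection{Approximate solutions of all orders}

\begin{lemma}\label{lem:approx}
There are maps $\zeta_M$ of Hardy type, $M\ge M_1$, each defined on some half-strip $S(R_M,2)$, such that $\zeta_{M_1}=\zeta$ and
\begin{equation}\label{approx}
\zeta_{M+1}-\zeta_M=O(\tau^{\nu-M}),\qquad F(\zeta_M(t))-\zeta_M(t+1)=O(\tau^{-M}).
\end{equation}
\end{lemma}

\begin{proof}
We construct them by induction, with the additional property
\begin{equation}\label{approxode}
\zeta_M'-X_{LM}(\zeta_M)=O(\tau^{-M}),
\end{equation}
which is clear for $M=M_1$. Suppose that $\zeta_M$ has been constructed. Then $\zeta_M-\zeta=O(\tau^{-\nu-2})$ and $\zeta_M=O(\tau^{-1/L})$. Hence
\[
g=X_{L(M+1)}(\zeta_M)-\zeta_M'
\]
is $O(\tau^{-M})$, and it is of Hardy type. Theorem~\ref{thm:linear}(1) gives $u=O(\tau^{\nu-M})$ of Hardy type with $u'=Au+g$. We put $\zeta_{M+1}=\zeta_M+u$. By~\eqref{lipX},
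\[
\zeta_{M+1}'-X_{L(M+1)}(\zeta_{M+1})=Au+X_{L(M+1)}(\zeta_M)-X_{L(M+1)}(\zeta_M+u)=O(\tau^{-M-1}).
\]
This completes the induction. From~\eqref{approxode} and Gronwall's lemma, $\zeta_M(t+1)-\Phi_1^{LM}(\zeta_M(t))=O(\tau^{-M})$. Together with~\eqref{trunc}, this gives the second estimate in~\eqref{approx}.
\end{proof}

\subsection{Resolution of the invariance equation}

\begin{lemma}\label{lem:true}
Equation~\eqref{eq:inv} has a holomorphic solution $\varphi$ on some $S(R,2)$ such that
\begin{equation}\label{allorders}
\varphi-\zeta_M=O(\tau^{\nu-M})\qquad\text{for all }M\ge M_1 .
\end{equation}
\end{lemma}

\begin{proof}
We fix $M_0\ge\max\{M_1,M_*+\nu\}$ and write $\varphi=\zeta_{M_0}+u$. Then~\eqref{eq:inv} becomes $\LL u=\NN(u)$, where
\[
\NN(u)(t)=F\big(\zeta_{M_0}(t)+u(t)\big)-\zeta_{M_0}(t+1)-\Psi(t)u(t).
\]
Let $\mathcal B$ be the closed unit ball of $\XX_{M_0-\nu-1}(R)$. Since $M_0-\nu-1\ge\nu+1$, we can use~\eqref{lipF} on $\mathcal B$. Together with~\eqref{approx} it gives
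\[
\|\NN(0)\|_{M_0}\le C,\qquad\|\NN(u_1)-\NN(u_2)\|_{M_0}\le C\|u_1-u_2\|_{M_0-\nu-1},
\]
for $u_1,u_2\in\mathcal B$, with $C$ independent of $R$ large. Let $\GG$ be given by Theorem~\ref{thm:linear}(2) for $M=M_0$. The inclusion of $\XX_{M_0-\nu}(R)$ in $\XX_{M_0-\nu-1}(R)$ has norm at most $1/R$. Hence, for large $R$, the map $\GG\circ\NN$ sends $\mathcal B$ to itself and is a contraction. Its fixed point lies in $\XX_{M_0-\nu}(R)$ and provides $\varphi$. This proves~\eqref{allorders} for $M=M_0$ and, by~\eqref{approx}, for $M\le M_0$.

Suppose that~\eqref{allorders} holds for some $M\ge M_0$ and put $d=\varphi-\zeta_{M+1}=O(\tau^{\nu-M})$. By~\eqref{lipF} and~\eqref{approx},
\[
\LL d=\big(F(\varphi)-F(\zeta_{M+1})-\Psi d\big)+\big(F(\zeta_{M+1})-\zeta_{M+1}(\cdot+1)\big)=O(\tau^{-M-1}).
\]
By Theorem~\ref{thm:linear}(2), for large $\tau$ there is $\tilde d=O(\tau^{\nu-M-1})$ with $\LL\tilde d=\LL d$. As $M-\nu\ge M_*$, item (3) of the same theorem shows that $d-\tilde d$ is flat. So~\eqref{allorders} holds for $M+1$.
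\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:main}}

We take $\varphi_j=\varphi$. From~\eqref{asympzeta} we have $t|\zeta|'/|\zeta|\to-\alpha$ on the real axis, so $|\zeta(\tau)|=\tau^{-\alpha+o(1)}$. By~\eqref{extension},
\[
\zeta(t)=\zeta(\tau)+O(|\zeta(\tau)|^2),\qquad\zeta'(t)=(\Id+o(1))\,\zeta'(\tau).
\]
By~\eqref{allorders} with $M=M_1$ and Cauchy's estimates, $\varphi-\zeta$ and $\varphi'-\zeta'$ are $O(\tau^{-\nu-2})$ for $|\im t|<1$. Since $\alpha\le1$, we conclude that
\[
\frac{\varphi(t)}{|\zeta(\tau)|}\to w,\qquad\frac{\tau\,\varphi'(t)}{|\zeta(\tau)|}\to-\alpha w .
\]
The first limit gives the estimates in (1). The second shows that $\re\langle\varphi',w\rangle<0$ on the convex set $S(R,1)$ if $R$ is large, so $\varphi$ is an injective immersion there. Since $0<\alpha\le1/k$, the vectors $\ee^{-2\pi\ii j\alpha}v$, $0\le j<k$, are distinct. Hence the images of the $\varphi_j$ are disjoint for large $R$.

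It remains to prove (2) and (3). Let $\AC$ be the ring of germs of functions $f$ which are holomorphic and bounded by a power of $\tau$ on some $S(R,h)$ with $h>1$, and such that for every $M$ there is $g\in\KK$ with $f-g=O(t^{-M})$ on the real axis. By~\eqref{allorders} the components of $\varphi$ belong to $\AC$. Using Taylor polynomials, so does the composition of $\varphi$ with any holomorphic germ.

\begin{lemma}\label{lem:ring}
Let $f\in\AC$, with $h$ as above, and let $1<h'<h$. On $|\im t|<h'$, either $f$ is flat or $f(t)/g(\tau)\to1$ for some $g\in\KK$ whose modulus lies between two powers of $t$. In the second case $1/f\in\AC$.
\end{lemma}

\begin{proof}
Suppose that $f$ is not flat on the real axis, and let $g\in\KK$ satisfy $f-g=O(t^{-M})$. If $M$ is large, then $t^{-a}\le|g|\le t^a$ eventually, with $a$ independent of $M$, and $f/g\to1$ on the real axis. Bounded elements of $\KK$ have derivative $o(1/t)$, and $\log|g|=O(\log t)$. It follows that $g'/g=O(1/t)$ and, by induction, $g^{(l)}=O(t^{-l}g)$ for all $l$.

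Let $T_\tau(s)$ be the Taylor polynomial of $g(\tau+s)$ at $s=0$, of a fixed degree larger than $M+a$. Then $T_\tau(s)=g(\tau)(1+O(1/\tau))$ on the complex disc $|s|<h$. The holomorphic function $f(\tau+s)-T_\tau(s)$ is $O(\tau^{C})$ on this disc, with $C>0$ independent of $M$, and it is $O(\tau^{-M})$ on its real diameter. By the two constants theorem it is $O(\tau^{C-\theta M})$ for $|s|\le h'$, where $\theta>0$ depends only on $h'/h$. Taking $M$ large we get $f(t)/g(\tau)\to1$. It is then immediate that $1/f\in\AC$.

If $f$ is flat on the real axis, the same argument with $T_\tau=0$ shows that it is flat on $|\im t|<h'$.
\end{proof}

For $g$ as in Lemma~\ref{lem:ring}, both $\log|g|/\log t$ and $g/|g|$ are bounded elements of $\KK$, so they converge. This proves (3).

We prove (2) by induction. Assume that the lift of $\varphi$ by the first $m$ blow-ups tends to $p_m$, and that its components $f_1,\dots,f_n$ in a chart centered at $p_m$ belong to $\AC$. This is true for $m=0$. The projection to $\C^n$ is Lipschitz near $p_m$ and $\varphi$ is not flat, so some $f_l$ is not flat. Any two elements of $\KK$ are comparable for $\preceq$. Hence, by Lemma~\ref{lem:ring}, there is an index $q$ such that every $f_l/f_q$ belongs to $\AC$ and has a finite limit $a_l$. The next lift tends to the point $p_{m+1}=[a_1:\dots:a_n]$ of the new exceptional divisor. Its components in a standard chart centered at that point are $f_q$ and $f_l/f_q-a_l$, $l\neq q$, which belong to $\AC$. This finishes the proof of Theorem~\ref{thm:main}.\qed

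\section{Examples}\label{sec:examples}

The following elementary examples explain the form of Theorem~\ref{thm:main}.

\subsection{Example 1. Components and single directions}\label{ex:component}

Let $n\ge3$ and
\[
F(z)=(z_1-z_1^2,\ z_2-z_2^3,\ \dots,\ z_n-z_n^{n+1}).
\]

\begin{claim}
The origin is an isolated fixed point and the hyperplane $\{z_1=0\}$ is a component of $\Char(P)$. However, every non-trivial orbit converging to $0$ is tangent to a coordinate axis.
\end{claim}

\begin{proof}
Here $P(z)=(-z_1^2,0,\dots,0)$, so $\Char(P)$ consists of that hyperplane and the point $[1:0:\dots:0]$. By the Leau--Fatou theorem, the $l$-th coordinate of the $m$-th point of a converging orbit is either zero for all large $m$, or has modulus asymptotic to $(lm)^{-1/l}$. The last coordinate of the second kind dominates the others.
\end{proof}

Thus the literal extension of the theorem of~\cite{LR20} to $n\ge3$ is false.

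\subsection{Example 2. On the necessity of hypothesis HZ}

For $F(x,y)=(x,y-y^2)$, the direction $[1:0]$ is a component of $\Char(P)$, and it is tangent to the curve of fixed points $\{y=0\}$. Every orbit converging to the origin lies in $\{x=0\}$, so none of them is tangent to $[1:0]$.

\subsection{Example 3. A parabolic curve without tangent}\label{ex:spiral}

Let $F$ be the time one map of
\[
\dot x=-x^2,\qquad\dot y=-y^2-(1+\ii)xy .
\]

\begin{claim}
The origin is an isolated fixed point of $F$, and $F$ has a parabolic curve which is not tangent to any direction.
\end{claim}

\begin{proof}
The vector field $X$ above vanishes only at the origin, and $F(z)-z=(\Id+o(1))X(z)$ as $z\to0$. This proves the first assertion. A direct computation shows that
\[
x(t)=\frac1t,\qquad y(t)=\frac1{\ii t+t^{1+\ii}/2}
\]
is a solution, so it satisfies~\eqref{eq:inv}. For large $R$ it is injective on $S(R,1)$ and tends to $0$. But $x(t)/y(t)=\ii+t^{\ii}/2$ has no limit.
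\end{proof}

\end{document}
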